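\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Om}{\Omega}
\newcommand{\clOm}{\overline{\Omega}}
\newcommand{\clC}{\overline{C}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Rb}{\mathbb{R}}
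\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\hil}{\mathrm{d}_\Omega}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Jc}{\mathcal{J}}

\begin{document}

\title{Rank Rigidity for Hilbert Geometries with a Finite Volume Core}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Islam proved that a discrete automorphism group of a properly convex domain is virtually cyclic or acylindrically hyperbolic once it contains a rank one isometry. We determine what happens without the rank one hypothesis, for all infinite groups that have finite covolume on a uniform neighborhood of an invariant convex set. Such a group is acylindrically hyperbolic, or has an infinite solvable normal subgroup, or is, up to finite groups, a higher rank lattice with restricted root system of type $A$. In particular, Zimmer's rank rigidity theorem extends from compact quotients to finite volume quotients and to strongly irreducible convex co-compact groups. We also extend Vey's irreducibility theorem to finite volume quotients.
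\end{abstract}

\maketitle

\section{Introduction}

Let $V=\Rb^{d+1}$ with $d\geq1$. An open set $\Om\subset\Pb(V)$ is a \emph{properly convex domain} if it is bounded and convex in some affine chart. Its group $\Aut(\Om)$ of projective automorphisms acts properly on $\Om$, preserving the Hilbert metric $\hil$ and the associated Busemann volume. Following \cite{Isl}, we call $(\Om,\G)$ a \emph{Hilbert geometry} when $\G\leq\Aut(\Om)$ is discrete.

An automorphism is a \emph{rank one isometry} if it translates along a projective geodesic $(a,b)\subset\Om$ that lies in no half triangle, that is, no $z\in\partial\Om$ satisfies $[a,z]\cup[z,b]\subset\partial\Om$. The main theorem of Islam \cite[Theorem 1.4]{Isl} says that a discrete group containing such an isometry is virtually cyclic or acylindrically hyperbolic. This leaves open which groups contain one, and what the other groups are. Zimmer \cite{Zim} answered these questions when $\Om/\G$ is compact and $\Om$ is \emph{irreducible}, meaning that the cone over $\Om$ is not a direct sum of two cones. We will work with a much larger class.

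\begin{definition}
A Hilbert geometry $(\Om,\G)$ has a \emph{finite volume core} if $\G$ is infinite and preserves a non-empty closed convex set $C\subset\Om$ whose $1$-neighborhood has finite volume modulo $\G$.
\end{definition}

This class contains all finite volume quotients $\Om/\G$. It also contains the \emph{naive convex co-compact} groups, for which $C/\G$ is compact. Among those are the \emph{convex co-compact} groups of \cite{DGK}, for which $C$ can be taken to be the \emph{convex core}: the closed convex hull in $\Om$ of the accumulation points in $\partial\Om$ of all orbits. No irreducibility, finite generation or absence of torsion is assumed.

In this generality, only the part of $\partial\Om$ that is reached by the group should matter. So we adapt a definition from \cite[Appendix A]{Isl}.

\begin{definition}\label{defn:rel}
Suppose $g\in\Aut(\Om)$ preserves a non-empty closed convex set $C\subset\Om$. Then $g$ is \emph{rank one relative to $C$} if it acts by a non-trivial translation along a projective geodesic $(a,b)\subset\Om$ and no $z\in\clC\cap\partial\Om$ satisfies $[a,z]\cup[z,b]\subset\partial\Om$. An element of $\G$ is \emph{orbitally rank one} if it is rank one relative to the closed convex hull of a $\G$-orbit.
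\end{definition}

Taking $C=\Om$ gives the rank one isometries of \cite{Isl}. We check in Section~\ref{sec:rankone} that the weaker orbital condition is enough for the conclusion of Islam's theorem. Our main result provides the converse and lists all the exceptions.

\begin{theorem}[see Section~\ref{sec:reduction}]\label{thm:main}
If $(\Om,\G)$ has a finite volume core, then exactly one of the following holds.
\begin{enumerate}
\item $\G$ is acylindrically hyperbolic and contains an orbitally rank one isometry.
\item $\G$ has an infinite solvable normal subgroup.
\item A finite index subgroup of $\G$ maps with finite kernel onto a lattice in a connected center-free simple Lie group whose Lie algebra is
\begin{equation}\label{eqn:list}
\mathfrak{sl}_r(\Rb),\quad\mathfrak{sl}_r(\Cb),\quad\mathfrak{sl}_r(\mathbb H)\quad(r\geq3),\qquad\text{or}\qquad\mathfrak e_{6(-26)}.
\end{equation}
\end{enumerate}
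In cases (2) and (3), $\G$ is not acylindrically hyperbolic. If $\G$ is naive convex co-compact, then in case (2) a finite index subgroup has infinite center, and in case (3) the lattice is uniform.
\end{theorem}

Let us compare this with earlier work beyond the case of compact $\Om/\G$. Islam found rank one elements in convex co-compact groups under hypotheses of hyperbolicity or relative hyperbolicity \cite[Appendix A]{Isl}. Recently, Dru\c tu--Spriano--Zbinden \cite{DSZ} proved a \emph{weak} rank rigidity theorem: a naive convex co-compact group that is not virtually cyclic is acylindrically hyperbolic or has linear divergence. Their theorem applies to many other classes of groups, but it needs a co-bounded action and does not identify the groups of linear divergence. Theorem~\ref{thm:main} identifies them, and it also allows non-compact cores.

\subsection*{Rank one versus higher rank}
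In the two most studied cases, we can describe the domain as well as the group. Recall that the irreducible symmetric domains of real rank at least two are the projectivized cones of positive definite Hermitian matrices associated with the list \eqref{eqn:list}.

\begin{theorem}[see Section~\ref{sec:finvol}]\label{thm:finvol}
Suppose $\Om$ is irreducible and $\Om/\G$ has finite volume. Then either
\begin{enumerate}
\item $\G$ contains a rank one isometry and is acylindrically hyperbolic, or
\item $\Om$ is a symmetric domain of real rank at least two and $\G$ is a lattice in $\Aut(\Om)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[see Section~\ref{sec:cc}]\label{thm:cc}
Suppose $\G\leq\Aut(\Om)$ is convex co-compact and strongly irreducible. Then either
\begin{enumerate}
\item $\G$ contains an isometry that is rank one relative to the convex core, and $\G$ is acylindrically hyperbolic, or
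\item $\Om$ is a symmetric domain of real rank at least two and $\Om/\G$ is compact.
\end{enumerate}
\end{theorem}

Each of these contains the dichotomy of \cite{Zim}. The finite volume hypothesis of Theorem~\ref{thm:finvol} matches the one in the Riemannian rank rigidity theorem \cite{Bal,BS}.

\subsection*{Applications}
Vey \cite{Vey} showed that a group acting co-compactly on an irreducible domain is strongly irreducible. Marquis asked whether Vey's theorem holds in finite volume \cite[Open question 2]{Mar}, and the uniqueness of the invariant domain in finite volume is listed as open in \cite[Section 1]{FH}. We settle the irreducibility and the uniqueness.

\begin{theorem}[see Section~\ref{sec:finvol}]\label{thm:vey}
Suppose $\Om/\G$ has finite volume. Then $\Om$ is the closed convex hull of every $\G$-orbit. If $\Om$ is irreducible, then $\G$ is strongly irreducible and preserves no other properly convex domain.
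\end{theorem}

Let $\widetilde{QH}(\G)$ be the space of quasi-morphisms of $\G$ modulo homomorphisms and bounded functions. The following extends \cite[Corollary 1.7]{Isl} from compact to finite volume quotients.

\begin{corollary}[see Section~\ref{sec:finvol}]\label{cor:qh}
Suppose $\Om$ is irreducible and $\Om/\G$ has finite volume. Then $\widetilde{QH}(\G)$ is infinite dimensional if $\G$ contains a rank one isometry, and is zero otherwise.
\end{corollary}

\subsection*{Outline of the paper}
Zimmer's proof relies on the facts that every boundary point is conical and that a dividing group of a non-symmetric irreducible domain is Zariski dense in $\mathrm{PGL}(V)$. We cannot assume either, and we study centralizers instead.

Part~\ref{part:prelim} collects preliminaries. Part~\ref{part:rankone} treats relative rank one isometries and the consequences of finite volume. Part~\ref{part:higher} is the core of the paper. There we show that a generic element of a strongly irreducible group either is rank one or has a centralizer of rank at least two, and that many such centralizers force the limit set to be the whole Furstenberg boundary. Part~\ref{part:proofs} reduces the general case to this one and proves the results stated above.

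Several ideas come from earlier work. The use of a non-discrete Zariski dense group of perspectivities in Section~\ref{sec:limit} follows Kleiner--Leeb \cite{KL}, and related arguments appear in \cite{Qui,Zim}. Lemma~\ref{lem:centralizer} is modeled on results of Mostow and Prasad--Raghunathan \cite{PR} for lattices. For co-compact actions, that lemma and the simplex in Lemma~\ref{lem:simplex} are forms of the flat torus theorem of Islam--Zimmer \cite{IZ}. The passage from rank one to acylindrical hyperbolicity through contraction is the strategy of \cite{Isl}.

\part{Preliminaries}\label{part:prelim}

\section{Cones and the Hilbert metric}

From now on, $\Om$ denotes one of the two open convex cones in $V$ over the domain, and subsets of the domain are replaced by the cones over them. Closures such as $\clOm$ and $\clC$ are taken in $V$. A subcone of $\Om$ is called compact if its projectivization is compact. We identify $\Aut(\Om)$ with $\{g\in\GL(V): g\Om=\Om,\ |\det g|=1\}$. We write $\clOm{}^*$ for the cone of linear forms that are non-negative on $\Om$, and we fix a Euclidean norm $|\cdot|$ on $V$.

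Write $x\leq y$ if $y-x\in\clOm$. For $x,y\in\clOm$, write $x\asymp_Ky$ if $K^{-1}y\leq x\leq Ky$, and $x\asymp y$ if this holds for some $K$. The classes of $\asymp$ are the open faces of $\clOm$, and $\Om$ is one of them. Whether $x+y\in\Om$ depends only on the classes of $x$ and $y$. For non-zero $x,y\in\partial\Om$, we have $x+y\notin\Om$ if and only if $[x,y]\subset\partial\Om$.

Each $x\in\Om$ defines a norm $\|v\|_x:=\inf\{t:-tx\leq v\leq tx\}$, and
\[
\hil(x,y)=\tfrac12\log\big(\|x\|_y\,\|y\|_x\big).
\]
The operator norm of $g\in\Aut(\Om)$ is $\|g\|_x=\|gx\|_x$, and it is at least $1$ because $|\det g|=1$. These formulas give the following, which we will use without further mention.

\begin{observation}\
\begin{enumerate}
\item The relation $\asymp_K$ is closed, and it is preserved by sums and by $\Aut(\Om)$.
\item If $x\asymp_Ky$ in $\Om$, then $\hil(x,y)\leq\log K$. If $\hil(x,y)\leq\log K$, then $x\asymp_Kty$ for some $t>0$.
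\item If $x_n\to x\neq0$, $y_n\to y\neq0$ and $\hil(x_n,y_n)$ is bounded, then $x\asymp y$.
\item If $g\in\Aut(\Om)$ and $\hil(x,gx)\leq R$, then $\|g^{\pm1}\|_x\leq e^{2R}$, that is, $gx\asymp_{e^{2R}}x$.
\item For fixed $x\in\Om$, the ratio of $|gx|$ to the Euclidean operator norm $\|g\|$ is bounded above and below on $\Aut(\Om)$.
\end{enumerate}
\end{observation}

\begin{fact}[{\cite[Proposition 3.1]{Ben00}}]\label{fact:benoist}
Suppose $\G\leq\GL(V)$ is irreducible and preserves $\Om$. Then $\G$ contains a proximal element, and the closure of the set of attracting lines of proximal elements lies in every non-empty closed $\G$-invariant subset of $\Pb(V)$.
\end{fact}

Let $\Lc\subset\clOm\setminus\{0\}$ be the cone over this proximal limit set, and let $\Lc^*\subset\clOm{}^*\setminus\{0\}$ be its analogue for the dual action. Let $\Om_{\min}$ be the interior of the convex hull of $\Lc$, and let
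\[
\Om_{\max}:=\{x\in V:\varphi(x)>0\text{ for all }\varphi\in\Lc^*\}.
\]
By Fact~\ref{fact:benoist}, every $\G$-invariant properly convex open cone lies, up to sign, between $\Om_{\min}$ and $\Om_{\max}$. These two cones do not change when we pass to an irreducible subgroup of finite index.

\section{Zariski dense subgroups}\label{sec:zariski}

Let $G$ be the group of real points of a Zariski connected semisimple linear algebraic group, and assume that $G$ is non-compact. Fix a Cartan subspace $\af$ and set $A:=\exp\af$. The centralizer of $A$ is $MA$ with $M$ compact. We denote by $\Sigma$ the restricted roots, by $\gf_\beta$ the root spaces, by $\Delta$ a set of simple roots and by $\af^{++}$ the open Weyl chamber. Let $W$ be the Weyl group, $w_0$ its longest element, $P$ the minimal parabolic subgroup and $\Fc:=G/P$. Pairs of the form $(hP,hw_0P)$ are called \emph{transverse}.

An element is \emph{loxodromic} if it has the form $g=hm\exp(v_g)h^{-1}$ with $m\in M$ and $v_g\in\af^{++}$. Its centralizer then lies in $hMAh^{-1}$. We set $g^+:=hP$ and $g^-:=hw_0P$. If $\xi$ is transverse to $g^-$, then $g^n\xi\to g^+$.

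\begin{fact}[\cite{Ben97}]\label{fact:cone}
Suppose $\G\leq G$ is Zariski dense. Then the vectors $v_g$, for loxodromic $g\in\G$, do not lie in a finite union of hyperplanes. The closure $\Lambda$ of the set of points $g^+$ is the unique minimal closed $\G$-invariant subset of $\Fc$.
\end{fact}

\begin{definition}
A loxodromic element $g$ is \emph{generic} if $v_g$ is not annihilated by any non-zero linear form $\sum_{\beta\in\Sigma}n_\beta\beta$ with integer coefficients $|n_\beta|\leq\dim G$.
\end{definition}

\begin{lemma}\label{lem:zariski}
Suppose $\G\leq G$ is Zariski dense.
\begin{enumerate}
\item Every non-empty open subset of $\Lambda$ is Zariski dense in $\Fc$.
\item The pairs $(g^+,g^-)$, for generic $g\in\G$, are dense in $\Lambda\times\Lambda$.
\item A $\G$-invariant subset of $\Lambda\times\Lambda$ with non-empty interior is dense.
\end{enumerate}
\end{lemma}
\begin{proof}
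(1) Finitely many translates of the open set cover $\Lambda$, the set $\Lambda$ is Zariski dense, and $\Fc$ is irreducible.

(2) By (1), transverse pairs are dense in $\Lambda\times\Lambda$. So it is enough to consider open sets $O_1\times O_2$ consisting of transverse pairs. Fact~\ref{fact:cone} gives a generic $g\in\G$ and $s,t\in\G$ with $sg^+\in O_1$ and $tg^-\in O_2$. Set $g_n:=sg^nt^{-1}$. In each irreducible proximal representation of $G$, after division by the $n$-th power of the top eigenvalue of $g$, the sequence $g_n$ converges to a rank one operator. By transversality its trace is non-zero. The same holds for $g_n^{-1}$. Applying this to the Tits representations, we see that $g_n$ is loxodromic for large $n$, that $(g_n^+,g_n^-)\to(sg^+,tg^-)$, and that $v_{g_n}=nv_g+O(1)$. So $g_n$ is generic for large $n$.

(3) Given non-empty open sets $O_1\times O_2$ and $O_1'\times O_2'$, choose a loxodromic $g\in\G$ with $g^+\in O_1'$ and $g^-\in O_2$. Choose $\xi\in O_1$ transverse to $g^-$ and $\eta\in O_2'$ transverse to $g^+$. For large $n$, the pair $(\xi,g^{-n}\eta)$ lies in $O_1\times O_2$ and its image under $g^n$ lies in $O_1'\times O_2'$.
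\end{proof}

\part{Rank one isometries and finite volume cores}\label{part:rankone}

\section{Relative rank one isometries are contracting}\label{sec:rankone}

In terms of cones, an \emph{axis} of $g\in\Aut(\Om)$ is a pair $a,b\in\partial\Om$ with $a+b\in\Om$, $ga=\lambda_+a$ and $gb=\lambda_-b$, where $\lambda_+>\lambda_->0$. The condition in Definition~\ref{defn:rel} becomes
\begin{equation}\label{eqn:H}
z+a\in\Om\quad\text{or}\quad z+b\in\Om\qquad\text{for every }z\in\clC\setminus\{0\}.
\end{equation}
It does not depend on the axis. Indeed, if $(a',b')$ is another axis, then applying $g^n$ to $a'+b'\asymp a+b$ and letting $n\to\pm\infty$ shows that the eigenvalues agree, that $a'\asymp a$ and that $b'\asymp b$.

\begin{observation}\label{obs:orbital}
Suppose $C$ is invariant under a finite index subgroup of $\G$, and $g\in\G$ is rank one relative to $C$. Then $g$ is rank one relative to the closed convex hull of any $\G$-orbit.
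\end{observation}
\begin{proof}
The cone $\{z\in\clOm: z\asymp_Ky\text{ for some }y\in\clC\}$ is closed and convex, and its non-zero points satisfy the alternative in \eqref{eqn:H}. For large $K$ it contains the given orbit.
\end{proof}

\begin{lemma}\label{lem:endpoints}
Suppose $g$ is rank one relative to $C$, with axis $(a,b)$. There are $\varphi_\pm\in\clOm{}^*$ with $\varphi_\pm\circ g=\lambda_\pm\varphi_\pm$ and $\varphi_+(a)=\varphi_-(b)=1$. For $z\in\clC\setminus\{0\}$,
\[
z+a\notin\Om\iff z\asymp a\iff\varphi_-(z)=0.
\]
The same holds with $b$ and $\varphi_+$ in place of $a$ and $\varphi_-$.
\end{lemma}
\begin{proof}
For $n\geq0$ we have $\lambda_+^{-n}g^n(a+b)\leq a+b$, so the operators $\lambda_+^{-n}g^n$ are bounded. Take $\varphi\in\clOm{}^*$ with $\varphi(a)=1$, and let $\varphi_+$ be a limit point of the Ces\`aro averages of $\lambda_+^{-n}\varphi\circ g^n$. Construct $\varphi_-$ in the same way from $g^{-1}$. Since $\lambda_+\neq\lambda_-$, we have $\varphi_+(b)=\varphi_-(a)=0$. Thus $z\asymp a$ implies $\varphi_-(z)=0$, which implies $z+a\notin\Om$.

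For the remaining implication, consider the closed $g$-invariant cone $S:=\{z\in\clC:z+a\notin\Om\}$. By \eqref{eqn:H} and compactness, there is $K$ with $a\leq K(z+b)$ for all unit vectors $z\in S$. Applying $\varphi_+$ shows that $\varphi_+\geq K^{-1}|\cdot|$ on $S$. Now fix $z\in S\setminus\{0\}$. The vectors $z_n:=\lambda_+^ng^{-n}z$ satisfy $\varphi_+(z_n)=\varphi_+(z)$, so they stay in a compact subset of $S\setminus\{0\}$. Hence $z_n+b\asymp_{K'}a+b$ with $K'$ independent of $n$. Apply $\lambda_+^{-n}g^n$ and let $n\to\infty$ to get $z\asymp_{K'}a$.
\end{proof}

We need the following consequence of \cite[Theorem 4.7]{Sis} and \cite[Theorem 1.2]{Osi}.

\begin{fact}[{see \cite[Theorem 12.2]{Isl}}]\label{fact:sisto}
Let $\G$ act properly by isometries on a proper geodesic space $X$. Suppose it preserves a family of geodesics that is closed under taking subsegments and joins any two points. Let $g\in\G$ be such that $n\mapsto g^nx_0$ is a quasi-isometric embedding. Suppose there are $R>0$ and $\pi:X\to\langle g\rangle x_0$ such that:
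\begin{enumerate}
\item $\pi$ moves the points of $\langle g\rangle x_0$ by at most $R$, and
\item if $\pi(x)$ and $\pi(y)$ are at distance at least $R$, then every geodesic of the family from $x$ to $y$ passes within $R$ of both.
\end{enumerate}
Then $\G$ is virtually cyclic or acylindrically hyperbolic.
\end{fact}

\begin{proposition}\label{prop:ah}
If a discrete group $\G\leq\Aut(\Om)$ contains an orbitally rank one isometry, then $\G$ is virtually cyclic or acylindrically hyperbolic.
\end{proposition}
\begin{proof}
Let $g\in\G$ be rank one relative to the $\G$-invariant set $C$, and fix $x_0\in C$. We apply Fact~\ref{fact:sisto} to $C$ with its projective segments. The orbit map of $\langle g\rangle$ is a quasi-isometric embedding because $g$ translates along a geodesic. For $x\in C$, define $k(x)\in\mathbb Z$ by
\[
(\lambda_+/\lambda_-)^{k(x)}\leq\varphi_+(x)/\varphi_-(x)<(\lambda_+/\lambda_-)^{k(x)+1},
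\]
and set $\pi(x):=g^{k(x)}x_0$. This map commutes with $g$, which gives (1).

Suppose (2) fails for arbitrarily large $R$. Then there are unit vectors $x_n,y_n\in C$ with $|k(x_n)-k(y_n)|\to\infty$ and $\hil(\pi(x_n),[x_n,y_n])\to\infty$. Translating by powers of $g$ and passing to a subsequence, we may assume that $k(x_n)=0$, $x_n\to x$ and $y_n\to y$. We treat the case $k(y_n)\to+\infty$, the other being symmetric. Then $\varphi_-(y)=0$, so $y\asymp a$ by Lemma~\ref{lem:endpoints}. If $\varphi_-(x)=0$, then $x\asymp a$, while $k(x_n)=0$ forces $\varphi_+(x)=0$. This is impossible, so $\varphi_-(x)>0$ and $x+a\in\Om$. Thus $x_n+y_n$ converges to $x+y\in\Om$, and the segments $[x_n,y_n]$ stay at bounded distance from $\pi(x_n)=x_0$. This is a contradiction.
\end{proof}

\section{Co-finite triples and displacement}

We will need to change the ambient domain during the proof. So we first replace finite volume by a coarse condition that survives such changes. Set
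\[
n_R(x):=\#\{\g\in\G:\hil(x,\g x)\leq R\}.
\]
This function is $\G$-invariant, and $n_R(x)\leq n_{R+2\hil(x,y)}(y)$. Let $B(x,R)$ denote the open Hilbert ball. We call a subset of $\Om$ \emph{thick} if it lies in $\G\Kc$ for some compact $\Kc\subset\Om$.

\begin{definition}\label{defn:triple}
A \emph{co-finite triple} $(\Om,C,\G)$ consists of an infinite discrete group $\G\leq\Aut(\Om)$ and a non-empty closed convex $\G$-invariant set $C\subset\Om$ with the following property. There are $R>0$ and countably many points $x_i\in C$ such that
\[
C\subset\bigcup_i\G\cdot B(x_i,R)\qquad\text{and}\qquad\sum_i\frac1{n_R(x_i)}<\infty.
\]
\end{definition}

\begin{lemma}\label{lem:triple}
A finite volume core gives a co-finite triple. For any co-finite triple $(\Om,C,\G)$:
\begin{enumerate}
\item the triple stays co-finite if $\G$ is replaced by a finite index subgroup, or $C$ by a non-empty closed convex invariant subset;
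\item there is $R_0$ such that every subset of $C$ on which $n_{R_0}$ is bounded is thick;
\item if $\G\leq H\leq\Aut(\Om)$, where $H$ is closed and unimodular and has an orbit in $C$, then $\G$ is a lattice in $H$. It is uniform if $C/\G$ is compact.
\end{enumerate}
\end{lemma}
\begin{proof}
Given a finite volume core $C$, let the points $x_i$ lift a maximal $2$-separated subset of $C/\G$. The balls $B(x_i,1)$ have disjoint images in $\Om/\G$, and the projection is at most $n_2(x_i)$-to-one on $B(x_i,1)$. The volume of a Hilbert ball of radius $1$ has a positive lower bound depending only on $d$ \cite{CV}. So Definition~\ref{defn:triple} holds with $R=2$.

(1) If $\G=\bigsqcup_{j=1}^m\G_0f_j$, use the points $f_jx_i$ and the radius $2R$. This works because at least $n_R(x)/m$ elements of $\G_0$ move $x$ by at most $2R$. For a subset $C_1\subset C$, discard the balls that miss $C_1$, choose a point of $C_1$ in each of the others, and use the radius $3R$.

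(2) On $\G\cdot B(x_i,R)$ we have $n_{3R}\geq n_R(x_i)$, and only finitely many of the numbers $n_R(x_i)$ lie below a given bound.

(3) Let $Hx_0\subset C$ and $E_i(r):=\{h\in H:hx_0\in B(x_i,r)\}$. By left invariance, the Haar measure of $E_i(2R)$ is at most the measure $m$ of the compact set $\{h:\hil(x_0,hx_0)\leq4R\}$. A coset $\G h$ that meets $E_i(R)$ meets $E_i(2R)$ in at least $n_R(x_i)$ points. So $\G\backslash H$ has measure at most $\sum_im/n_R(x_i)$. The last assertion holds because $H$ acts properly.
\end{proof}

By a \emph{block algebra} we mean a subalgebra of $\End(V\otimes\Cb)$ that, for some basis and some block sizes, consists of the block diagonal matrices in which each block is upper triangular with constant diagonal. Its group of units is nilpotent. Every connected nilpotent Lie subgroup of $\GL(V)$ lies in a block algebra, by the generalized weight space decomposition for its Lie algebra.

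\begin{lemma}\label{lem:displacement}
Suppose $(\Om,C,\G)$ is co-finite, $H\leq\G$, and $(x_n)$ is a sequence in $C$ with $\sup_n\hil(x_n,hx_n)<\infty$ for each $h\in H$.
\begin{enumerate}
\item If $\{x_n\}$ is thick, then a subsequence stays at bounded distance from an orbit of the centralizer of $H$ in $\G$.
\item If $\{x_n\}$ is not thick, then there are $u_n\in\G\setminus\{1\}$ whose eigenvalues all tend to $1$ and such that each set $\{hu_nh^{-1}:h\in H\}$ lies in a block algebra. In particular, the orders of the $u_n$ (which may be infinite) tend to infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $x_n=\g_ny_n$ with $y_n$ in a compact set. Choose a finite set $F\subset H$ with the same linear span as $H$. For $h\in F$, the element $\g_n^{-1}h\g_n$ moves $y_n$ a bounded distance, so it takes finitely many values. Pass to a subsequence on which it is constant for each $h\in F$. Then $\g_n\g_1^{-1}$ centralizes $H$, and $\hil(x_n,\g_n\g_1^{-1}x_1)$ is bounded.

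(2) By Lemma~\ref{lem:triple}, we may assume that $n_{R_0}(x_n)\to\infty$. John's theorem gives $k_n\in\GL(V)$ with $|k_nv|\leq\|v\|_{x_n}\leq\sqrt{d+1}\,|k_nv|$ for all $v$. If $\hil(x_n,\g x_n)\leq R$, then $k_n\g k_n^{-1}$ lies in a compact subset of $\GL(V)$ that depends only on $R$. So the pigeonhole principle gives $u_n\in\G\setminus\{1\}$ with $k_nu_nk_n^{-1}\to1$. For the same reason $k_nhk_n^{-1}$ stays in a compact set for each $h\in H$, and therefore $k_nhu_nh^{-1}k_n^{-1}\to1$.

Choose a finite set $F\subset H$ such that the operators $\Ad(h)$ on $\End(V)$, for $h\in F$, have the same span as $\Ad(H)$. By the Zassenhaus--Kazhdan--Margulis theorem \cite[Theorem 8.16]{Rag}, the identity has a neighborhood in $\GL(V)$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Apply this to $k_n\G k_n^{-1}$. For large $n$, the elements $hu_nh^{-1}$ with $h\in F$ lie in a block algebra. By linearity, so do those with $h\in H$.
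\end{proof}

\begin{corollary}\label{cor:face}
Suppose $(\Om,C,\G)$ is co-finite, $x_0\in C$, and $z\in\clC\cap\partial\Om$ is a non-zero vector with $\g z\asymp z$ for all $\g\in\G$. If the ray $\{z+\e x_0:0<\e\leq1\}$ is thick, then $\G$ has infinite center. Otherwise, $\G$ has nilpotent normal subgroups of arbitrarily large (possibly infinite) order.
\end{corollary}
\begin{proof}
For each $\g$ we have $\g(z+\e x_0)\asymp_Kz+\e x_0$ with $K$ independent of $\e$. The ray is unbounded in $\Om$. Apply Lemma~\ref{lem:displacement} with $H=\G$, and in the second case take the normal closures of the $u_n$.
\end{proof}

\part{Higher rank}\label{part:higher}

\section{Centralizers and limit sets}\label{sec:limit}

This section involves no convexity. We use the notation of Section~\ref{sec:zariski}, and $\G\leq G$ is discrete and Zariski dense. Write $\af=\bigoplus_s\af_s$ according to the irreducible components of $\Delta$.

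Let $g=hm\exp(v_g)h^{-1}\in\G$ be loxodromic, with centralizer $Z_g$ in $\G$. The homomorphism $Z_g\subset hMAh^{-1}\to\af$ has finite kernel and discrete image. Let $\af_g$ be the span of the image. We call $g$ \emph{wide} if $\dim\af_g\geq2$ and $\af_g$ projects injectively to each $\af_s$.

\begin{theorem}\label{thm:full}
If the pairs $(g^+,g^-)$, for wide $g\in\G$, are dense in $\Lambda\times\Lambda$, then $\Lambda=\Fc$.
\end{theorem}

For example, if $G$ is simple and $\Lambda\neq\Fc$, then some loxodromic element of $\G$ has virtually cyclic centralizer.

Identify the transverse pairs in $\Lambda\times\Lambda$ with the closed set
\[
\Xi:=\{hMA\in G/MA: hP\in\Lambda\text{ and }hw_0P\in\Lambda\}.
\]
The finite group $W$ acts on $G/MA$ on the right, so $W_\Lambda:=\{w\in W:\Xi w\subset\Xi\}$ is a subgroup. For $J\subset\Delta$, let $P_J\supset P$ be the standard parabolic subgroup whose Levi factor has simple roots $J$. Let $\Sigma_J$ be the root system of this Levi factor and $w_J$ the longest element of its Weyl group.

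\begin{lemma}\label{lem:walls}
Under the hypothesis of Theorem~\ref{thm:full}, we can write $\Delta=J_1\cup\dots\cup J_k$, where $w_{J_i}\in W_\Lambda$ and no $J_i$ contains an irreducible component of $\Delta$.
\end{lemma}
\begin{proof}
For a wide element $g=hm\exp(v_g)h^{-1}$, let $W_g:=\{w\in W:w\af^{++}\cap\af_g\neq\emptyset\}$. If $w\in W_g$, then some $z\in Z_g$ projects into $w\af^{++}$, since a lattice in $\af_g$ meets every non-empty open cone. This $z$ is loxodromic with $(z^+,z^-)=(hwP,hww_0P)$. So $hMA$ lies in
\[
\Xi(W_g):=\{x\in\Xi:xw\in\Xi\text{ for all }w\in W_g\}.
\]
These sets are closed and $\G$-invariant, and there are finitely many of them. By hypothesis they cover $\Xi$, so one of them has non-empty interior. By Lemma~\ref{lem:zariski}(3) it equals $\Xi$. Thus $W_g\subset W_\Lambda$ for some wide $g$.

Choose a plane in $\af_g$ containing $v_g$, and a half circle in it from $v_g$ to $-v_g$. No root vanishes identically on this plane. So the half circle passes through chambers $c_0\af^{++},\dots,c_k\af^{++}$, with $c_0=1$, $c_k=w_0$ and $c_i\in W_g$, and it crosses walls at points $v_1,\dots,v_k$. The roots that change sign at $v_i$ are exactly those that vanish there. Hence $c_i=c_{i-1}w_{J_i}$, where $J_i$ is the set of simple roots vanishing at $c_{i-1}^{-1}v_i$. In particular $w_{J_i}\in W_\Lambda$. Since $v_i$ has a non-zero component in every $\af_s$, the set $J_i$ contains no component of $\Delta$. Finally, $w_0=w_{J_1}\cdots w_{J_k}$ lies in no proper standard parabolic subgroup of $W$, so the sets $J_i$ cover $\Delta$.
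\end{proof}

\begin{proposition}\label{prop:saturated}
Suppose $w_J\in W_\Lambda$ and $J$ contains no irreducible component of $\Delta$. Then $\Lambda$ is a union of fibers of $G/P\to G/P_J$.
\end{proposition}

The idea is that the limit set is carried along by the natural identifications between opposite fibers. Composing four of these identifications gives a symmetry of the part of $\Lambda$ in a single fiber. There are so many such symmetries that they act transitively.

\begin{proof}
Write $P_J=LU^+$, let $LU^-$ be the opposite parabolic subgroup, and represent $w_J$ by an element of $L$. Set $Q:=L\cap w_0Pw_0^{-1}$ and $Y:=L/Q$. Define $\iota^\pm:Y\to\Fc$ by
\[
\iota^+(lQ):=lw_JP\qquad\text{and}\qquad\iota^-(lQ):=lw_0P.
\]
The group $U^\pm$ fixes $\iota^\pm(Y)$ pointwise. The map $(u,y)\mapsto u\iota^\pm(y)$ is an isomorphism from $U^\mp\times Y$ onto a Zariski open subset of $\Fc$. For $h\in G$, let
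\[
Y^\pm(h):=\{y\in Y:h\iota^\pm(y)\in\Lambda\}.
\]
Then
\begin{equation}\label{eqn:Y}
Y^\pm(hu)=Y^\pm(h)\ \text{ for }u\in U^\pm,\qquad Y^\pm(hl)=l^{-1}Y^\pm(h)\ \text{ for }l\in L.
\end{equation}

\begin{claim}\label{claim:equal}
If $Y^+(h)$ and $Y^-(h)$ are both non-empty, then they are equal.
\end{claim}
\noindent\emph{Proof of Claim.}
Call $y,y'\in Y$ opposite if $(y,y')=(lQ,lw_JQ)$ for some $l\in L$. The points opposite to a given one form a non-empty Zariski open set. Suppose $y\in Y^-(h)$ and $y'\in Y^+(h)$ are opposite, with $l$ as above. This says that $hlMA\in\Xi$. Hence $hlw_JMA\in\Xi$, which says that
\begin{equation}\label{eqn:swap}
y\in Y^+(h)\qquad\text{and}\qquad y'\in Y^-(h).
\end{equation}

Fix $y'\in Y^+(h)$. Since $\Lambda$ is Zariski dense, so is the set of $(u,y)\in U^+\times Y$ such that $y\in Y^-(hu)$ and $y$ is opposite to $y'$. For such a pair, \eqref{eqn:Y} and \eqref{eqn:swap} give $y\in Y^+(hu)=Y^+(h)$. So $Y^+(h)$ is Zariski dense in $Y$. The same argument with $U^-$ shows that $Y^-(h)$ is Zariski dense. Thus every point of either set is opposite to a point of the other, and \eqref{eqn:swap} proves the claim.

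\medskip
Every point of $\Lambda$ belongs to a transverse pair in $\Lambda\times\Lambda$. So after conjugating $\G$, it is enough to assume that $P,w_0P\in\Lambda$ and to prove that $Y_0:=Y^+(1)=Y^-(1)$ is all of $Y$. Let $H$ be the stabilizer of $Y_0$ in $L$, which is a closed subgroup. For $(u,v)\in U^+\times U^-$ in a Zariski open neighborhood of $(1,1)$, there is a unique decomposition
\[
v^{-1}u=u'\,l(u,v)\,v'\qquad\text{with }u'\in U^+,\ l(u,v)\in L,\ v'\in U^-.
\]
The map $l$ is regular there, and $l(1,1)=1$.

\begin{claim}\label{claim:holonomy}
If $Y^-(u)$ and $Y^+(v)$ are non-empty, then $l(u,v)\in H$.
\end{claim}
\noindent\emph{Proof of Claim.}
By \eqref{eqn:Y}, $Y^+(u)=Y^-(v)=Y_0$. So Claim~\ref{claim:equal} gives $Y^-(u)=Y^+(v)=Y_0$. Set $l:=l(u,v)$ and $h:=vu'$, so that $hl=uv'^{-1}$. Then $Y^+(h)=Y_0$ and $Y^-(h)=lY^-(hl)=lY_0$. By Claim~\ref{claim:equal} again, $lY_0=Y_0$. This proves the claim.

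\medskip
Let $H^\circ$ be the identity component of the Lie group $H$, let $H'$ be the Zariski closure of $H^\circ$, and let $\mathfrak h\subset\mathfrak h'$ be their Lie algebras. Apply Lemma~\ref{lem:zariski}(1) near $w_0P$ and near $P$. It shows that, within any neighborhood of $(1,1)$, the pairs $(u,v)$ of Claim~\ref{claim:holonomy} form a Zariski dense subset of $U^+\times U^-$. If the neighborhood is small, then $l(u,v)\in H^\circ$ for these pairs. So $l$ takes all its values in $H'$.

Let $\pr$ be the projection of $\gf=\uf^+\oplus\mathfrak l\oplus\uf^-$ onto $\mathfrak l$. For $X^\pm\in\uf^\pm$, the commutator formula gives
\[
l\big(\exp(tX^+),\exp(tX^-)\big)=\exp\big(t^2\pr[X^+,X^-]+O(t^3)\big).
\]
So $\mathfrak h'$ contains $\mathfrak i:=\pr[\uf^+,\uf^-]$, which is an ideal of $\mathfrak l$. This ideal contains the coroots of all roots in $\Sigma\setminus\Sigma_J$. The span of these coroots is $W$-invariant: reflections in $\Sigma_J$ permute them, and every other reflection is along a vector of the span. By the hypothesis on $J$, the span meets each $\af_s$ non-trivially, so it equals $\af$.

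Thus $\af\subset\mathfrak i$. For $\beta\in\Sigma_J$ we have $\gf_\beta=[\af,\gf_\beta]$, so $\gf_\beta$ lies in $\mathfrak i$ and then in $[\mathfrak i,\mathfrak i]$. By Chevalley's theorem \cite[Corollary 7.9]{Bor}, $[\mathfrak h',\mathfrak h']=[\mathfrak h,\mathfrak h]$. Hence $\gf_\beta\subset\mathfrak h$ for all $\beta\in\Sigma_J$. By the Bruhat decomposition of $L$, the sets $\exp\gf_\beta$ generate a group that is transitive on $Y$. So $Y_0=Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
By Lemma~\ref{lem:walls} and Proposition~\ref{prop:saturated}, the preimage of $\Lambda$ in $G$ is invariant under right multiplication by $P_{J_1},\dots,P_{J_k}$. These subgroups generate $G$.
\end{proof}

\section{Strongly irreducible groups}\label{sec:irreducible}

We call a co-finite triple $(\Om,C,\G)$ \emph{reduced} if $\G$ is strongly irreducible and $\Om=\Om_{\max}$. Fix such a triple and a point $x_0\in C$. Passing to a finite index subgroup, we assume that the Zariski closure $G$ of $\G$ is Zariski connected.

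The group $G$ is reductive because it is irreducible. Its center preserves the attracting line of a proximal element, so it consists of scalars and is finite. Thus $G$ is semisimple, and in particular $\G$ is not virtually cyclic. By proximality, the weight space of the highest restricted weight $\chi_0$ of $V$ is a line. So loxodromic elements and their inverses are proximal. A compact connected normal subgroup of $G$ lies in $M$ and fixes this line pointwise, so it is trivial by irreducibility.

Whenever we study a single loxodromic element $g$, we choose $A$ and $\Delta$ so that $g=m\exp(v_g)$.

\begin{lemma}\label{lem:centralizer}
If $g\in\G$ is generic and $R>0$, then $\{x\in C:\hil(x,gx)\leq R\}$ lies within bounded distance of $Z_gx_0$.
\end{lemma}
\begin{proof}
Suppose there are points $x_n$ in this set with $\hil(x_n,Z_gx_0)\to\infty$. Apply Lemma~\ref{lem:displacement} with $H=\langle g\rangle$. Case (1) cannot occur, so we get elements $u_n$ as in case (2). We will show that $u_n\in MA$. Since their eigenvalues tend to $1$ and $\G$ is discrete, they then lie in the finite group $\G\cap M$ for large $n$. This contradicts the fact that their orders tend to infinity.

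Fix $n$. Let $N\leq\G$ be generated by the elements $g^ku_ng^{-k}$, $k\in\mathbb Z$, and let $\mathcal B$ be the complex algebra generated by $N$. It lies in a block algebra. So taking semisimple parts is a homomorphism $x\mapsto x_s$ from $\mathcal B$ onto a subalgebra isomorphic to $\Cb^j$, with $j\leq d+1$. Conjugation by $g$ preserves this subalgebra, so $g':=g^{(d+1)!}$ centralizes it. Therefore $[g',u_n]$ lies in $N_1:=\{x\in N:x_s=1\}$. The centralizer of $g'$ lies in $MA$, so it is enough to show that $N_1$ is trivial.

The group $N_1$ is discrete and unipotent, so it is a lattice in its Zariski closure $U$ \cite[Chapter II]{Rag}. As $g$ normalizes this lattice, $|\det\Ad(g)|_{\uf}|=1$, where $\uf$ is the Lie algebra of $U$. The space $\uf$ is also invariant under the hyperbolic part $\Ad(\exp v_g)$. Distinct roots take distinct non-zero values on $v_g$, and the Lie algebra of $MA$ has no non-zero nilpotent element. Hence $\uf=\bigoplus_{\beta\in\Sigma}(\uf\cap\gf_\beta)$. With $n_\beta:=\dim(\uf\cap\gf_\beta)$, the determinant condition reads $\sum n_\beta\beta(v_g)=0$. Since $g$ is generic, $\sum n_\beta\beta=0$.

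On the other hand, $A$ normalizes $U$, and the split solvable group $AU$ fixes a point of $\Fc$ by the Borel fixed point theorem \cite[Proposition 15.2]{Bor}. The fixed points of $A$ are the points $wP$ with $w\in W$. So all roots with $n_\beta>0$ lie in one positive system. This forces $\uf=0$.
\end{proof}

\begin{lemma}\label{lem:cyclic}
If $g\in\G$ is generic and $\dim\af_g=1$, then $g$ is rank one relative to $C$, and it has an axis $(a,b)$ with $a,b\in\clC$.
\end{lemma}
\begin{proof}
Since $g^{\pm1}$ are proximal and preserve $\Om$, the normalized powers $\lambda_+^{-n}g^n$ and $\lambda_-^ng^{-n}$ converge to projections $\varphi_+(\cdot)a$ and $\varphi_-(\cdot)b$. Here $\lambda_\pm$ are the extreme eigenvalues, $a,b\in\clC$, $\varphi_\pm\in\clOm{}^*$ and $\varphi_+(b)=\varphi_-(a)=0$.

Suppose $z\in\clC\cap\partial\Om$ is non-zero and $gz\asymp z$. Then $g$ has bounded displacement on the ray $z+\e x_0$. Since $\langle g\rangle$ has finite index in $Z_g$, Lemma~\ref{lem:centralizer} shows that this ray stays at bounded distance from $\langle g\rangle x_0$. So $z\asymp a$ or $z\asymp b$. In particular, exactly one of $\varphi_+(z)$ and $\varphi_-(z)$ vanishes.

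Applying this to $z=a+b$ shows that $a+b\in\Om$. It also shows that the $g$-invariant convex cone $\clC\cap\ker\varphi_+\cap\ker\varphi_-$ is zero, because any $z$ in its relative interior satisfies $gz\asymp z$. Now let $z\in\clC\setminus\{0\}$. If $\varphi_+(z)>0$, then $\lambda_+^{-n}g^nz+b\in\Om$ for large $n$, and so $z+b\in\Om$. Otherwise $\varphi_-(z)>0$, and likewise $z+a\in\Om$.
\end{proof}

\begin{lemma}\label{lem:simplex}
If $g\in\G$ is generic, then the convex hull of the restrictions to $\af_g$ of the weights of $V$ is a simplex of dimension $\dim\af_g$. If moreover $\dim\af_g\geq2$, then $g$ is wide.
\end{lemma}
\begin{proof}
For $v\in\af$, let $f(v):=\max_\chi\chi(v)$, where $\chi$ runs over the weights of $V$. As $v$ has trace zero, $f(v)>0$ for $v\neq0$. On $E:=\Rb\oplus\af_g$, set $F(t,v):=t+f(v)$. For $p=(t,v)\in E$, choose $z\in Z_g$ whose image in $\af_g$ is closest to $v$, and set $\xi(p):=e^tzx_0\in C$. Since $M$ is compact,
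\[
\log\|\xi(p)\|_{\xi(w)}=F(p-w)+O(1)\qquad\text{for all }p,w\in E.
\]
There is $K$ with $g\xi(p)\asymp_K\xi(p)$ for all $p$, and the same relation then holds for the sums $\xi(p)+\xi(q)$. By Lemma~\ref{lem:centralizer}, each such sum is $\asymp_{K'}\xi(r)$ for some $r\in E$, with $K'$ uniform. Also, $\|x+y\|_{\xi(w)}$ is within a factor $2$ of the larger of $\|x\|_{\xi(w)}$ and $\|y\|_{\xi(w)}$ when $x,y\in\Om$. So for fixed $p,q\in E$ there are $r_n\in E$ with
\[
F(r_n-w)=\max\{F(np-w),F(nq-w)\}+O(1),
\]
uniformly in $n$ and $w$. The choices $w=0$ and $w=r_n$ bound $F(r_n)$ and $F(-r_n)$ from above by $O(n)$. So $r_n/n$ has a limit point $r$, and by homogeneity
\[
F(r-w)=\max\{F(p-w),F(q-w)\}\qquad\text{for all }w\in E.
\]

Order $E$ by declaring $p\preceq w$ when $F(p-w)\leq0$. We have shown that any two elements have a least upper bound. By Yudin's theorem \cite[Chapter 3]{AT}, a closed pointed cone that defines a lattice order on a finite dimensional space is spanned by a basis. So the cone $\{F\leq0\}$ is simplicial, and so is its polar cone, which is spanned by the forms $(1,\chi|_{\af_g})$. This proves the first assertion.

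Let $k:=\dim\af_g$. The normal fan of the simplex has $k+1$ rays. So the functions on $\af_g$ that are linear on each cone of the fan form a space of dimension at most $k+1$. This space is therefore spanned by $f$ and the linear forms.

Since $f(v)=\max_{w\in W}\chi_0(wv)$, we have $f=\sum_sf_s$, where $f_s(v):=f(v_s)$ and $v_s$ is the component of $v$ in $\af_s$. Each $f_s$ is convex, and their sum is linear on each cone of the fan. So each $f_s$ is linear on each cone. Hence there are constants $c_s$ with
\[
f_s(v)+f_s(-v)=c_s\big(f(v)+f(-v)\big)\qquad\text{for all }v\in\af_g.
\]
Taking $v=v_g$ shows that $c_s>0$. Thus $v_s\neq0$ for every non-zero $v\in\af_g$.
\end{proof}

Let $G^\circ$ be the identity component of the Lie group $G$.

\begin{proposition}\label{prop:reduced}
One of the following holds.
\begin{enumerate}
\item Some element of $\G$ is rank one relative to $C$ and has an axis with endpoints in $\clC$.
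\item $G^\circ$ is a center-free simple group with Lie algebra in the list \eqref{eqn:list}, it preserves $\Om_{\min}$ and $\Om_{\max}$, and $\G\cap G^\circ$ is a lattice in $G^\circ$. The lattice is uniform if $C/\G$ is compact.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose (1) fails. By Lemmas~\ref{lem:cyclic} and \ref{lem:simplex}, every generic element of $\G$ is wide. So $\Lambda=\Fc$ by Lemma~\ref{lem:zariski}(2) and Theorem~\ref{thm:full}. The equivariant map $\Fc\to\Pb(V)$ that sends $P$ to the highest weight line carries $\Lambda$ onto the proximal limit set. So that set is $G$-invariant. By connectedness $G^\circ$ preserves $\Lc$, and likewise $\Lc^*$. Hence $G^\circ$ preserves $\Om_{\min}$ and $\Om_{\max}=\Om$. Its center consists of positive scalars, so it is trivial.

By Fact~\ref{fact:benoist}, $\Lc\subset\clC$, so $\Om_{\min}\subset C$. Take $x_0\in\Om_{\min}$. Then $G^\circ x_0\subset C$, and Lemma~\ref{lem:triple} gives the statements about lattices.

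Now fix a generic $g\in\G$. Its displacement is constant on $Ax_0\subset C$. By Lemma~\ref{lem:centralizer} and properness of the action, $\af_g=\af$. Since $g$ is wide, $\Delta$ is irreducible and $\dim\af\geq2$. As $G$ has no compact factor, $G^\circ$ is simple.

By Lemma~\ref{lem:simplex}, the orbit $W\chi_0$ is the vertex set of a simplex with $r:=\dim\af+1$ vertices. The group $W$ acts faithfully and transitively on the vertices, and reflections act as transpositions. So $W$ is the symmetric group $S_r$ in its standard reflection representation. Thus $\Sigma$ has type $A_{r-1}$ with $r\geq3$, and $\chi_0$ is a multiple of the fundamental weight of an end node. The real simple Lie algebras with such a restricted root system are those in \eqref{eqn:list}.
\end{proof}

The next result will let us recognize the domain. In its statement, $\asymp$ refers to the cone $\Om_{\max}$.

\begin{proposition}\label{prop:symmetric}
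In case (2) of Proposition~\ref{prop:reduced}, one of the following holds.
\begin{enumerate}
\item $\Om_{\min}=\Om_{\max}$ is the symmetric domain of $G^\circ$.
\item There are non-zero $x,z\in\clOm_{\min}$ such that $x\notin\Om_{\max}$, $x+z\asymp x$, and $x-\delta z\notin\clOm_{\min}$ for all $\delta>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Jc$ be the Jordan algebra of $r\times r$ Hermitian matrices over $\Rb$, $\Cb$, $\mathbb H$ or $\mathbb O$ that corresponds to $G^\circ$, with its trace form $\langle\cdot,\cdot\rangle$; see \cite{FK}. The group $G^\circ$ acts irreducibly on $\Jc$ and preserves the self-dual cone $\Jc_+$ of positive definite elements. The orbit of the highest weight ray is the cone $X$ of positive multiples of primitive idempotents. With the roots written as $\epsilon_i-\epsilon_j$, the highest restricted weight of $\Jc$ is $2\epsilon_1$. After replacing $\Jc$ by its dual if necessary, $\chi_0=2s\epsilon_1$ for some $s>0$.

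The representation $V$ is absolutely irreducible because it is proximal. Averaging a vector of $\Om$ gives a non-zero vector fixed by a maximal compact subgroup. By the Cartan--Helgason theorem \cite[Chapter V, Theorem 4.1]{Hel}, such a representation is determined by $\chi_0$, and $\langle\chi_0,\beta\rangle/\langle\beta,\beta\rangle$ is an integer for each root $\beta$. So $s$ is a positive integer. The span of $\{w^s:w\in X\}$ in $\mathrm{Sym}^s\Jc$ has the same properties, so we may identify it with $V$. After adjusting the sign, $\Lc=\{w^s:w\in X\}$, and $\Lc^*$ consists of the forms $w^s\mapsto\langle y,w\rangle^s$ with $y\in X$. If $s=1$, then $\Om_{\min}=\Jc_+=\Om_{\max}$.

Suppose $s\geq2$. Let $e_1,\dots,e_r$ be the diagonal idempotents, and let $u$ be the matrix with entries $1$ in positions $(1,2)$ and $(2,1)$ and $0$ elsewhere. Then $w_\pm:=\frac12(e_1+e_2\pm u)\in X$. Set $x:=e_1^s+e_2^s$ and $z:=w_+^s$. Taking $y=e_3$ shows that $x\notin\Om_{\max}$. Since $w_++w_-=e_1+e_2$, we have
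\[
\langle y,w_+\rangle^s\leq2^s\big(\langle y,e_1\rangle^s+\langle y,e_2\rangle^s\big)\qquad\text{for all }y\in X.
\]
So $x+z\asymp x$. Finally, the linear form $w^s\mapsto\langle u,w\rangle^2(\operatorname{tr}w)^{s-2}$ is non-negative on $\clOm_{\min}$, zero at $x$ and positive at $z$.
\end{proof}

\part{Rank rigidity and applications}\label{part:proofs}

\section{Reduction to the irreducible case: Proof of Theorem~\ref{thm:main}}\label{sec:reduction}

\begin{proposition}\label{prop:reduction}
Suppose $(\Om,C,\G)$ is co-finite, the Zariski closure of $\G$ is Zariski connected, and every non-zero $\G$-invariant closed convex subcone of $\clC$ meets $\Om$. Then there are $\G$-invariant subspaces $V_1\subset V_0\subset V$ and a reduced triple $(\Om',C',\G')$ in $V_0/V_1$ with the following properties. Here $C_0:=C\cap V_0$ and $\pi:V_0\to V_0/V_1$ is the projection.
\begin{enumerate}
\item The action on $\Pb(V_0/V_1)$ defines a surjection $\G\to\G'$ with finite kernel.
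\item $\pi(C_0)=C'$. If $z\in\clC_0$ and $\pi z\in\Om'$, then $z\in\Om$.
\item If an element of $\G'$ is rank one relative to $C'$ and has an axis with endpoints in $\overline{C'}$, then its preimages in $\G$ are rank one relative to $C_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V_0$ be a minimal invariant subspace with $V_0\cap\clC\neq\{0\}$. By hypothesis $C_0$ is non-empty, so $\clC_0=V_0\cap\clC$. The triple $(\Om,C_0,\G)$ is co-finite by Lemma~\ref{lem:triple}. Let $V_1$ be a maximal proper invariant subspace of $V_0$. The representation $\rho$ of $\G$ on $V_0/V_1$ is irreducible, and it is strongly irreducible by Zariski connectedness. By minimality $V_1\cap\clC=\{0\}$. So $|\pi x|$ is comparable to $|x|$ on $\clC_0$, and $\pi(\clC_0)$ is a closed convex cone containing no line. It has non-empty interior by irreducibility.

(1) Fix $x_0\in C_0$. Up to multiplicative constants, $\|\g\|\leq|\g x_0|\leq|\rho(\g)\pi x_0|\leq\|\rho(\g)\|$. So $\|\rho(\g)\|\,\|\rho(\g)^{-1}\|\to\infty$ as $\g$ leaves finite sets. Hence $\dim V_0/V_1\geq2$, and the projective action has finite kernel and discrete image $\G'$.

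(2) Let $\Om'$ be the cone $\Om_{\max}$ of $\G'$ that contains the interior of $\pi(\clC_0)$. Choose a linear form $\varphi_0$ that is positive on $\pi(\clC_0)\setminus\{0\}$, and a linear form $\psi$ that is positive on $\clOm\setminus\{0\}$. The forms $\varphi_0\circ\pi$ and $\psi$ are comparable on $\clC_0$. So there is $K\geq1$ such that, whenever $x,y\in\clC_0$ and $x\leq y$,
\[
\varphi_0(\rho(\g)\pi x)\leq K\varphi_0(\rho(\g)\pi y)\qquad\text{for all }\g\in\G.
\]
By Fact~\ref{fact:benoist}, each form defining $\Om'$ is a limit of positive multiples of forms $\varphi_0\circ\rho(\g)$. Hence $K\pi y-\pi x\in\overline{\Om'}$. Any $y\in C_0$ dominates some $x\in\clC_0$ with $\pi x\in\Om'$, so $C':=\pi(C_0)$ lies in $\Om'$. Moreover
\[
\mathrm d_{\Om'}(\pi x,\pi y)\leq\hil(x,y)+\log K\qquad\text{for }x,y\in C_0.
\]
If $m$ is the order of the kernel and $n'$ is the counting function of $\G'$, this gives
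\begin{equation}\label{eqn:count}
n_R(x)\leq m\cdot n'_{R+\log K}(\pi x).
\end{equation}

Suppose $x_n\in C_0$ converge to $z$ and $\pi z\in\Om'$. By \eqref{eqn:count} and Lemma~\ref{lem:triple}(2), we can write $x_n=\g_ny_n$ with $y_n$ in a compact subcone of $C_0$. Since $\G$ acts properly on $\Om'$, the $\g_n$ take finitely many values. So $z\in\Om$. It follows that $C'=\pi(\clC_0)\cap\Om'$ is closed in $\Om'$. By \eqref{eqn:count}, the images of the points in Definition~\ref{defn:triple} show that $(\Om',C',\G')$ is co-finite.

(3) Let $g\in\G$ map to such an element, with $\rho(g)a'=\lambda_+a'$ and $\rho(g)b'=\lambda_-b'$ for the endpoints $a',b'$. The non-empty compact convex set $\pi^{-1}(a')\cap\clC_0$ is invariant under $\lambda_+^{-1}g$, so it contains a fixed vector $a$. Choose $b$ over $b'$ in the same way. By (2), the pair $(a,b)$ is an axis of $g$, and \eqref{eqn:H} for $C'$ implies \eqref{eqn:H} for $C_0$.
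\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the Zariski identity component of the Zariski closure of $\G$, and set $\G_0:=\G\cap H$. By Lemma~\ref{lem:triple}, $(\Om,C,\G_0)$ is co-finite.

\medskip\noindent\textbf{Case 1.} \emph{Some non-zero $\G_0$-invariant closed convex subcone of $\clC$ misses $\Om$.}
A point $z$ in its relative interior satisfies $\g z\asymp z$ for all $\g\in\G_0$. By Corollary~\ref{cor:face}, $\G_0$ has nilpotent normal subgroups of arbitrarily large order, and it has infinite center if $C/\G$ is compact. Let $S$ be the solvable radical of $H$. By Zariski density, a nilpotent normal subgroup of $\G_0$ maps into the finite center of $H/S$. So $\G\cap S$ is infinite, and (2) holds.

\medskip\noindent\textbf{Case 2.} \emph{There is no such subcone.}
Apply Proposition~\ref{prop:reduction} to $\G_0$, and then Proposition~\ref{prop:reduced} to the reduced triple. Its second alternative gives (3), with a uniform lattice if $C/\G$ is compact. Its first alternative gives an element of $\G_0$ that is rank one relative to $C_0$. This element is orbitally rank one in $\G$ by Observation~\ref{obs:orbital}. Since $\G'$ is not virtually cyclic, neither is $\G$. So Proposition~\ref{prop:ah} gives (1).

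\medskip
It remains to see that the alternatives exclude each other. An infinite normal subgroup of an acylindrically hyperbolic group is acylindrically hyperbolic \cite[Corollary 1.5]{Osi}, so it is not solvable. The space $\widetilde{QH}$ is infinite dimensional for acylindrically hyperbolic groups \cite[Corollary 1.2]{BBF}, and this class is closed under passing to finite index subgroups. The same space vanishes for lattices in higher rank simple groups with finite center \cite[Theorem 21]{BM}, and it is unchanged by a quotient with finite kernel. So $\G$ is not acylindrically hyperbolic in cases (2) and (3). Finally, the Borel density theorem shows that (2) and (3) are incompatible.
\end{proof}

\section{Finite volume quotients}\label{sec:finvol}

In this section $\Om/\G$ has finite volume. Since $\Om$ has infinite volume, $\G$ is infinite, and $(\Om,\Om,\G)$ is co-finite. Our main tool is that a ray which moves away from an invariant convex cone is thick.

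\begin{lemma}\label{lem:ray}
Let $D\subset\clOm$ be a $\G$-invariant closed convex cone. Suppose $p\in\clOm$, $c\in D$ and $p+c\in\Om$. Suppose also that some $\psi\in\clOm{}^*$ vanishes at $p$ and is positive on $D\setminus\{0\}$. Then $\{p+\e c:0<\e\leq1\}$ is thick.
\end{lemma}
\begin{proof}
Let $R_0$ be as in Lemma~\ref{lem:triple} and $K:=e^{2R_0}$. If $\g$ moves $p+\e c$ by at most $R_0$, then $\g p+\e\g c\leq K(p+\e c)$. This gives $\g p\leq K(p+c)$, and applying $\psi$ gives $\psi(\g c)\leq K\psi(c)$. Since $\g c\in D$, the norm $|\g(p+c)|$ is bounded independently of $\e$. So $\g$ lies in a fixed finite set, and $n_{R_0}$ is bounded on the ray.
\end{proof}

\begin{proposition}\label{prop:minimal}
Let $D\subset\clOm$ be a non-zero $\G$-invariant closed convex cone.
\begin{enumerate}
\item If $D$ meets $\Om$, then $D=\clOm$.
\item If $D\subset\partial\Om$, then $\Om$ is reducible.
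\end{enumerate}
\end{proposition}
\begin{proof}
(1) Suppose $D\neq\clOm$. By Straszewicz's theorem, $\clOm$ is the closed convex hull of its exposed rays. So some $p\notin D$ spans an exposed ray. Let $\psi$ expose it, and let $c\in D\cap\Om$. By Lemma~\ref{lem:ray}, the ray $p+\e c$ stays at bounded distance from $\G c\subset D$. So $p\asymp z$ for some non-zero $z\in D$. Then $\psi(z)=0$, a contradiction.

(2) We first construct a thick ray that moves away from $D$. Fix $x_0\in\Om$ and a compact convex base $D_1$ of $D$. Let $t>0$ be maximal such that $p:=x_0-tc_0\in\clOm$ for some $c_0\in D_1$. The convex set $x_0-tD_1$ misses $\Om$. So some linear form $\psi$ is positive on $\Om$ and non-positive on $x_0-tD_1$. Then $\psi(p)=0$ and $\psi$ is positive on $D\setminus\{0\}$. Let $c$ lie in the relative interior of $D$. Then $p+c\in\Om$, and by Lemma~\ref{lem:ray} the ray $p+\e c$ lies in $\G\Kc$ for some compact $\Kc$.

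Next we take a limit to obtain a thick ray that moves toward $D$. Choose $\e_n\to0$ and positive multiples $g_n$ of elements of $\G$ such that $g_n(p+\e_nc)\to x'\in\Om$. After passing to a subsequence, $g_np\to p'$ and $\e_ng_nc\to c'\in D$, with $p'+c'=x'$. For $0<\tau\leq1$, the point
\[
c'+\tau p'=\lim_{n\to\infty}\tau g_n\big(p+(\e_n/\tau)c\big)
\]
lies in $\Om$, and hence in $\G\Kc$. So the ray $\{c'+\e x':0<\e\leq1\}$ is thick.

We claim that every $y\in D$ is dominated by a multiple of $c'$. We may assume that $y\leq x'/2$. Then $g_n^{-1}y\leq p+\e_nc$ for large $n$, so $\psi(g_n^{-1}y)\leq\e_n\psi(c)$. Since $g_n^{-1}y\in D$ and $c$ lies in the relative interior of $D$, we get $g_n^{-1}y\leq K\e_nc$ with $K$ independent of $n$. Applying $g_n$ and taking the limit gives $y\leq Kc'$, as claimed. In particular $c'\neq0$ and $\g c'\asymp c'$ for all $\g\in\G$.

By Corollary~\ref{cor:face}, $\G$ has a central element $\zeta\neq1$. For large $K$, the closed convex invariant cone $\{x\in\clOm:\zeta x\asymp_Kx\}$ meets $\Om$, so it equals $\clOm$ by (1). Hence $\zeta$ preserves every extreme ray of $\clOm$. So $\clOm$ is the direct sum of its intersections with the eigenspaces of $\zeta$. As $\zeta$ is not a scalar, $\Om$ is reducible.
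\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vey}]
The first assertion is Proposition~\ref{prop:minimal}(1). Suppose $\Om$ is irreducible, and pass to a finite index subgroup whose Zariski closure is Zariski connected. By Proposition~\ref{prop:minimal}, the only non-zero invariant closed convex subcone of $\clOm$ is $\clOm$ itself. So Proposition~\ref{prop:reduction} applies, with $C_0=\Om$ and $V_0=V$.

If $V_1$ contained a vector $v\neq0$, then a line $x+\Rb v$ through a point $x\in\Om$ would meet $\partial\Om$ at a point $z$ with $\pi z=\pi x\in\Om'$. This contradicts Proposition~\ref{prop:reduction}(2). So $V_1=\{0\}$ and $\G$ is strongly irreducible. The set $\Om=C'$ is open and closed in $\Om'=\Om_{\max}$, so $\Om=\Om_{\max}$. Also $\Om=\Om_{\min}$ by Proposition~\ref{prop:minimal}(1). So there is no other invariant properly convex domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finvol} and Corollary~\ref{cor:qh}]
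By Theorem~\ref{thm:vey}, the triple $(\Om,\Om,\G)$ is reduced and $\Om_{\min}=\Om_{\max}$. Apply Proposition~\ref{prop:reduced}. In its first case, $\G$ contains a rank one isometry and is not virtually cyclic, so it is acylindrically hyperbolic. In its second case, alternative (2) of Proposition~\ref{prop:symmetric} is impossible, since $x+z\asymp x$ implies $x-\delta z\in\clOm_{\max}$ for small $\delta$. So $\Om$ is the symmetric domain of $G^\circ$, and $\G$ is a lattice in $\Aut(\Om)$. This proves the theorem.

The space $\widetilde{QH}(\G)$ is infinite dimensional in the first case \cite{BBF} and zero in the second \cite{BM}. In the second case $\G$ is therefore not acylindrically hyperbolic, so it contains no rank one isometry by Proposition~\ref{prop:ah}. This proves the corollary.
\end{proof}

\section{Convex co-compact groups}\label{sec:cc}

\begin{proof}[Proof of Theorem~\ref{thm:cc}]
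Let $C$ be the convex core and $x_0\in C$. We first recall two properties from \cite{DGK}, with their short proofs.

\medskip\noindent(a) \emph{If $x\in\clC\cap\partial\Om$ is non-zero and $y\asymp x$, then $y\in\clC$.}
The ray $y+\e x_0$ stays at bounded distance from the ray $x+\e x_0\subset C$, so it is thick. Hence $\g_n^{-1}(y+\e_nx_0)$ converges projectively to some $q\in\Om$, for suitable $\e_n\to0$ and $\g_n\in\G$. Then $\g_nq$ converges projectively to $y$, so $y\in\clC$.

\medskip\noindent(b) \emph{$\clC=\clOm_{\min}$.}
Let $p$ span an extreme ray of $\clC$. Then $p\in\partial\Om$, and by (a) the open face of $p$ in $\clOm$ is that ray. The points $p+\e x_0$ stay at bounded distance from an orbit in $\Om_{\min}$, so this face meets $\clOm_{\min}$. Thus $\clC\subset\clOm_{\min}$. The other inclusion follows from Fact~\ref{fact:benoist}.

\medskip
Now apply Proposition~\ref{prop:reduction} to a suitable finite index subgroup of $\G$. By strong irreducibility its hypothesis holds, and $V_0=V$, $V_1=\{0\}$. So $(\Om_{\max},C,\G)$ is a reduced triple. The first case of Proposition~\ref{prop:reduced} gives conclusion (1), by Proposition~\ref{prop:reduction}(3), Observation~\ref{obs:orbital} and Proposition~\ref{prop:ah}.

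In the second case, suppose $x$ and $z$ are as in Proposition~\ref{prop:symmetric}(2). The points $x+\e x_0$ and $x+z+\e x_0$ of $C$ stay at bounded distance in $\Om_{\max}$. Since $C$ is closed in $\Om_{\max}$ and $C/\G$ is compact, they also stay at bounded distance in $\Om$. So $x+z\asymp x$ for the order of $\Om$, and therefore $x-\delta z\asymp x$ for small $\delta>0$. By (a) and (b), $x-\delta z\in\clOm_{\min}$, a contradiction. Hence $\Om_{\min}=\Om=\Om_{\max}$ is the symmetric domain of $G^\circ$. By (b) we have $C=\Om$, so $\Om/\G$ is compact.
\end{proof}

\begin{remark}
Theorem~\ref{thm:cc} fails for naive convex co-compact groups, which is why Theorem~\ref{thm:main}(3) describes only the group. Take $s\geq2$ in the proof of Proposition~\ref{prop:symmetric}, and view $V$ as the space of homogeneous polynomials of degree $s$ restricted to $X$. The functions $\langle\cdot,Q\rangle^s$ with $Q\in\Jc_+$ form one projective $G^\circ$-orbit in $\Om_{\max}$. A sum $\sum_{i=1}^N\langle\cdot,Q_i\rangle^s$ is within a factor $N^s$ of $\langle\cdot,\sum_iQ_i\rangle^s$. By Carath\'eodory's theorem, the convex hull of the orbit lies at bounded distance from the orbit. So a uniform lattice in $G^\circ$ is naive convex co-compact in $\Om_{\max}$, although $\Om_{\min}\neq\Om_{\max}$.
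\end{remark}

\end{document}
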